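# Singularities of finite-dimensional Dyson equations: the complete list of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under primitivity and boundedness assumptions, the density generated by a quadratic vector equation has only square root and cubic root singularities. In finite dimensions we remove both assumptions, for the more general matrix Dyson equation. At every point of its support the density has leading exponent $12/\kappa-1$ for an integer $\kappa\ge 8$, and every such integer occurs. In particular, the density can vanish only with leading exponent $1/2$, $1/3$, $1/5$ or $1/11$. At a spectral edge that is not an atom, it either vanishes like a square root or diverges with exponent at most $-1/4$. The same holds for every self-adjoint polynomial in free semicircular variables.

**Keywords:** Dyson equation, density of states, algebraic singularity, operator-valued semicircular element, Novikov–Shubin invariant.

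## 1. Introduction

The limiting eigenvalue distribution of a large Hermitian random matrix with an $n\times n$ block structure is encoded in finitely many quadratic equations. For independent entries they form the quadratic vector equation
$$-\frac1{m_x}=z+a_x+\sum_{y=1}^n s_{xy}m_y,\qquad x=1,\dots,n, \tag{1.1}$$
where $a_x\in\mathbb R$, $s_{xy}=s_{yx}\ge0$, and $z$ and $m_x$ lie in the upper half-plane. Correlated blocks lead to the matrix Dyson equation
$$-m^{-1}=z+a+S[m],\qquad S[m]=\sum_{i=1}^d A_imA_i,\qquad \operatorname{Im}m>0, \tag{1.2}$$
with Hermitian $n\times n$ matrices $a,A_1,\dots,A_d$. The function $\frac1n\operatorname{Tr}m(z)$ is the Stieltjes transform of a probability measure $\rho$. We ask which singularities $\rho$ can have.

The main theorem of Ajanki, Erdős and Krüger [1, Theorem 2.6], a quantitative form of [2], answers this for (1.1) when $(s_{xy})$ is primitive and $m$ is bounded. Only square root edges and cubic root cusps occur. Alt, Erdős and Krüger [3] extended this dichotomy to (1.2) under the flatness condition $c\operatorname{Tr}x\le S[x]\le C\operatorname{Tr}x$ for $x\ge0$. Huang, Su and Xu [11] obtained it for periodic symmetric and for non-backtracking matrices $(s_{xy})$, again where $m$ is bounded.

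Without such assumptions the exponents are known to be rational, because $m$ is algebraic; see Shlyakhtenko and Skoufranis [20]. Their values have been found in special cases. For (1.1) with $a=0$, Krüger and Renfrew [15] showed that a blow-up at the origin has exponent $-\ell/(\ell+2)$ with $\ell\in\mathbb N$; see also Kolupaiev [14]. For (1.2) with $a=0$, Kargin characterized regularity at the origin [12] and found the same exponents when $d=2$ [13]. Fronk, Krüger and Nemish [9] classified the edges of quadratic polynomials in free semicircular variables.

Here we determine all leading exponents of (1.2), with no assumption on the data or on the spectral point:

| $\kappa$ | 8 | 9 | 10 | 11 | 12 | 13 | 14 | 15 | 16 | … |
|---|---|---|---|---|---|---|---|---|---|---|
| $12/\kappa-1$ | $\frac12$ | $\frac13$ | $\frac15$ | $\frac1{11}$ | $0$ | $-\frac1{13}$ | $-\frac17$ | $-\frac15$ | $-\frac14$ | … |

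Our results concern the leading exponent for fixed finite-dimensional data. We do not obtain estimates uniform in $n$, as [1, 3] do under their assumptions. The list is sharp for (1.2). For (1.1) we exhibit a new exponent, but do not determine which part of the list is attained.

## 2. Set-up and main results

### 2.1. The density

Fix Hermitian $a,A_1,\dots,A_d\in\mathbb C^{n\times n}$. For every matrix $b$ with $\operatorname{Im}b>0$ the equation
$$-m^{-1}=b+a+S[m] \tag{2.1}$$
has exactly one solution $m(b)$ with $\operatorname{Im}m>0$ [10]. Equation (1.1) is the case where $a$ is diagonal and the $A_i$ are the matrices $\sqrt{s_{xx}}E_{xx}$, $\sqrt{s_{xy}/2}\,(E_{xy}+E_{yx})$ and $\mathrm i\sqrt{s_{xy}/2}\,(E_{xy}-E_{yx})$ for $x<y$.

**Theorem 2.1 (Classification of singularities).** *The measure $\rho$ consists of finitely many atoms and a part with a density $\rho(\tau)$. For every $\tau_0$ in the support of this density there are an integer $\kappa\ge8$, constants $c_\pm\ge0$ not both zero, and $\delta>0$ such that*
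$$\rho(\tau_0\pm\omega)=\omega^{12/\kappa-1}\big(c_\pm+O(\omega^\delta)\big),\qquad\omega\downarrow0. \tag{2.2}$$
*Every integer $\kappa\ge8$ occurs for suitable data.*

Call the data *decomposable at $\tau_0$* if there are non-zero subspaces $\mathcal V,\mathcal W\subset\mathbb C^n$ with $\dim\mathcal V+\dim\mathcal W=n$ such that $A\mathcal V\perp\mathcal W$ for all $A\in\{a+\tau_0,A_1,\dots,A_d\}$. Flatness excludes this.

**Theorem 2.2 (Edges, indecomposable data and centered data).** *Suppose in Theorem 2.1 that $\tau_0$ is not an atom.*

1. *If $\tau_0\in\partial\operatorname{supp}\rho$, then $\kappa=8$ or $\kappa\ge16$.*
2. *If the data are not decomposable at $\tau_0$, then $\kappa\in\{8,9,12\}$.*
3. *If $a=0$ and $\tau_0=0$, then $6$ divides $\kappa$. Equivalently, the exponent is $-\ell/(\ell+2)$ for an integer $\ell\ge0$.*

**Corollary 2.3 (Polynomials).** *Theorem 2.1 and Theorem 2.2(1) hold for the distribution of any self-adjoint polynomial, with scalar or matrix coefficients, in free semicircular variables.*

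### 2.2. Rational operators

Let $\ell_1,\dots,\ell_d$ be the creation operators on the full Fock space, with vacuum $\Omega$, so that $\ell_i^*\ell_j=\delta_{ij}$. The free semicircular variables $s_i=\ell_i+\ell_i^*$ generate a von Neumann algebra $\mathcal M$ with the faithful vacuum trace $\varphi$. We write $\mathbb E$ for the entrywise application of $\varphi$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\operatorname{Tr}\otimes\varphi$. By [10, 17],
$$m(b)=\mathbb E(L-b)^{-1},\qquad L=-a+\sum_iA_i\otimes s_i,$$
so $\rho$ is the spectral distribution of $L$.

Let $\mathcal U$ be the algebra of operators affiliated with $\mathcal M$. A square matrix over $\mathcal U$ is invertible exactly when it is injective. A *pencil* is a square matrix with entries affine in the $s_i$. A matrix over $\mathcal U$ is *rational* if it equals $UY^{-1}V$ for an injective pencil $Y$ and complex matrices $U,V$.

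The generalized singular values $\mu_u(X)$, $u>0$, satisfy [8]
$$\mu_{u+v}(X+Y)\le\mu_u(X)+\mu_v(Y),\qquad \mu_{u+v}(XY)\le\mu_u(X)\mu_v(Y). \tag{2.3}$$
We measure the size of $X$ by
$$N_X(\eta)=\int_0^\infty\min\{1,\eta^2\mu_u(X)^2\}\,du .$$
By (2.3), $N_{X+Y}\le 4(N_X+N_Y)$.

**Convention 2.4 (Comparison relations and Puiseux functions).** The relations $f\lesssim g$ and $f\sim g$ are one-sided and two-sided bounds for small values of the running parameter, with constants that may depend on the data. A *Puiseux function* is given for small $\eta>0$ by a convergent Laurent series in some $\eta^{1/\nu}$ with finite principal part. Semialgebraic functions are of this kind, and real Puiseux functions form a real closed field [6]. Hence eigenvalues, eigenvectors, Cholesky factors and orthonormal bases built from Puiseux matrices can be chosen Puiseux.

The results above are derived from the following theorem.

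**Theorem 2.5 (Singular values of rational operators).** *If $R$ is rational and unbounded, then $N_R(\eta)\sim\eta^{12/\kappa}$ as $\eta\downarrow0$, for an integer $\kappa\ge8$.*

This sharpens Miyagawa's theorem [18] that a rational operator in $L^2$ is bounded.

### 2.3. Outline of proofs

Although $m$ may diverge at the real axis, the tuple $T=(-mA_i)_i$ stays bounded after a change of basis. The singularity comes from the irreducible composition factors of its limit that have spectral radius one. In Section 4 we attach to each such factor a weight $w\in\{\frac13,\frac12,1\}$. This uses a reduction to one scalar equation, as in [1, 3].

Section 5 contains the main estimate. If $t$ is the spectral mass at scale $\eta$, then $T$ approaches a factor of weight $w$ at least at the rate $t^w$. In Section 6 we turn this into inequalities between Puiseux exponents, with constants in $\frac1{12}\mathbb Z$. The inequalities survive rounding down to $\frac1{12}\mathbb Z$, and the rounded exponents still bound $N_R$. So the true exponent already lies on this grid.

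## 3. Factorization of the resolvent

We regard a tuple $T=(T_1,\dots,T_d)$ of square matrices as a row, so that $TT^*=\sum T_iT_i^*$. Put $\Phi_T[X]=\sum T_iXT_i^*$, and let $\operatorname{rad}T$ be the square root of the spectral radius of $\Phi_T$. If $\operatorname{rad}T<1$, then $T$ is similar to a tuple with $TT^*<1$. We use the standard Fock space factorization (cf. [17])
$$L_T:=1-\sum_iT_i\otimes s_i+\sum_iT_i^2=\Big(1-\sum_iT_i\otimes\ell_i^*\Big)\Big(1-\sum_iT_i\otimes\ell_i\Big). \tag{3.1}$$

For a matrix $X$ over $\mathcal M$, let $\widehat X(\mathbf i)$ be the coefficient of the word $\mathbf i=i_1\dots i_p$ in $X\Omega$. Since $\varphi$ is a trace, $\mathbb E[XY^*]=\sum_{\mathbf i}\widehat X(\mathbf i)\widehat Y(\mathbf i)^*$. If $\operatorname{rad}T<1$, both factors in (3.1) are inverted by Neumann series, and
$$\widehat{L_T^{-1}}(\mathbf i)=T^{\mathbf i}:=T_{i_1}\cdots T_{i_p}. \tag{3.2}$$
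If in addition $TT^*+BB^*\le1$, then
$$\mathbb E\big[L_T^{-1}B(L_T^{-1}B)^*\big]=\sum_{p\ge0}\Phi_T^p[BB^*]\le1. \tag{3.3}$$

Let $m$ be any solution of (2.1), for any $b$. Set $T_i=-mA_i$, $P=\operatorname{Im}m$, $Q=-\operatorname{Im}m^{-1}$ and $Z=\operatorname{Im}b$. Direct computation gives
$$L-b=m^{-1}L_T,\qquad m^*Qm=P, \tag{3.4}$$
$$P=\Phi_T[P]+mZm^*,\qquad Q=Z+S[P]=Z+\sum_iT_i^*QT_i. \tag{3.5}$$

A tuple $C$ is *critical* if it has no non-trivial common invariant subspace and $\operatorname{rad}C=1$. By the Perron–Frobenius theorem for irreducible positive maps [7], $1$ is then a simple eigenvalue of $\Phi_C$ and of its adjoint, with positive definite eigenvectors. After a similarity $C$ is *normalized*, meaning $CC^*=1$. Let $\sigma>0$ satisfy $\sum C_i^*\sigma C_i=\sigma$ and $\operatorname{Tr}\sigma=1$. On rectangular matrices define
$$M_{T,C}X=\sum_iT_iXC_i^*,\qquad\langle X,Y\rangle_\sigma=\operatorname{Tr}(\sigma X^*Y).$$

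**Lemma 3.1 (Contraction).** *Let $C$ be normalized critical and $M=M_{T,C}$.*

1. *If $TT^*+BB^*=1$, then $M$ is a contraction for $\|\cdot\|_\sigma$, and*
$$2\operatorname{Re}\langle X,(1-M)X\rangle_\sigma=\sum_i\|T_i^*X-XC_i^*\|_\sigma^2+\|B^*X\|_\sigma^2. \tag{3.6}$$
2. *If $Q>0$ and $\sum T_i^*QT_i\le Q$, then $M$ is a contraction for $\|X\|_Q:=\|Q^{1/2}X\|_2$.*
3. *If $\operatorname{rad}T\le1$, the algebraic multiplicity of the eigenvalue $1$ of $M$ is the multiplicity of $C$ as a composition factor of $T$.*

*Proof.* We have $\sum\|T_i^*X\|_\sigma^2+\|B^*X\|_\sigma^2=\|X\|_\sigma^2=\sum\|XC_i^*\|_\sigma^2$ and $\langle Y,MX\rangle_\sigma=\sum\langle T_i^*Y,XC_i^*\rangle_\sigma$. This gives (1). For (2), write $Q^{1/2}MX$ as the row $(Q^{1/2}T_iX)_i$ times the isometric column $(C_i^*)_i$.

For (3), triangularization reduces the claim to irreducible $T$, and we may assume $TT^*\le1$. By (3.6), a fixed point satisfies $X^*T_i=C_iX^*$. Now use Schur's lemma and the fact that a contraction has no Jordan block at $1$. ∎

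## 4. Weights of critical tuples

**Lemma 4.1 (A curve of solutions).** *Let $C$ be critical. There are Hermitian data $(a,A)$ and a holomorphic curve $(m(\Theta),z(\Theta))$ of solutions of $-m^{-1}=z+a+S[m]$, defined near $\Theta=0$, with the following properties.*

1. *The tuple $(-m(0)A_i)_i$ equals $C$ or $C\oplus C^*$, where $C^*=(C_i^*)_i$.*
2. *The Taylor coefficients of $m$ are Hermitian, those of $z$ are real, and $P_0:=m'(0)$ is positive definite.*
3. *The function $z$ vanishes at $0$ to order $k\in\{2,3,\infty\}$.*

*Proof.* Suppose first that $C$ is similar to $C^*$. Taking the real or imaginary part of an intertwiner, we find an invertible Hermitian $m_0$ with $C_im_0=m_0C_i^*$. Put $T^0=C$. In the other case put $T^0=C\oplus C^*$ and $m_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}$.

In both cases $A_i=-m_0^{-1}T_i^0$ and $a=-m_0^{-1}-S[m_0]$ are Hermitian. The linearization of (2.1) at $(m,b)=(m_0,0)$ is
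$$(1-\Phi_{T^0})[\delta m]=m_0\,\delta b\,m_0 .$$

In the first case the kernel and cokernel of $1-\Phi_C$ are spanned by positive definite matrices $P_0$ and $Q_0$, with $\operatorname{Tr}Q_0P_0=1$. Since $\operatorname{Tr}Q_0m_0^2>0$, the implicit function theorem applies. All solutions $(m,z)$ near $(m_0,0)$ form a curve parametrized by $\Theta=\operatorname{Tr}Q_0(m-m_0)$, with $m=m_0+\Theta P_0+O(\Theta^2)$ and $z=O(\Theta^2)$. The symmetry $(m,z)\mapsto(m^*,\bar z)$ gives (2).

In the second case $1-\Phi_{T^0}$ is invertible on the off-diagonal blocks by Lemma 3.1(3). Allowing $b=\operatorname{diag}(z_1,z_2)$, we obtain in the same way a surface of solutions, with one parameter for each diagonal block. Setting both parameters equal to $\Theta$ gives
$$m=m_0+\Theta\operatorname{diag}(P_1,P_2)+O(\Theta^2),\qquad z_j=O(\Theta^2),\qquad P_j>0.$$
The matrix $e=\operatorname{diag}(1,-1)$ anticommutes with $a$ and all $A_i$. Multiplying (2.1) by $em+me$ and taking the trace therefore gives $z_1\operatorname{Tr}m_{11}=z_2\operatorname{Tr}m_{22}$. Put $\lambda=(\operatorname{Tr}m_{22}/\operatorname{Tr}m_{11})^{1/4}$, which is holomorphic and positive for real $\Theta$, and put $\Lambda=\operatorname{diag}(\lambda,\lambda^{-1})$. Then $\Lambda m\Lambda$ solves (2.1) with the scalar parameter $z=\lambda^{-2}z_1=\lambda^2z_2$. This is the required curve.

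It remains to restrict $k$. By (2),
$$\operatorname{Im}m(\Theta)=(P_0+O(|\Theta|))\operatorname{Im}\Theta,\qquad|\operatorname{Im}z(\Theta)|\lesssim|\Theta|^{k-1}|\operatorname{Im}\Theta|. \tag{4.1}$$
Suppose $4\le k<\infty$. For small $\eta>0$ the equation $z(\Theta)=\mathrm i\eta$ has roots with arguments close to $\frac{\pi}{2k}$ and $\frac{5\pi}{2k}$, or to $\frac{3\pi}{2k}$ and $\frac{7\pi}{2k}$, according to the sign of the leading coefficient. Both lie in the upper half-plane. Since $m(\Theta)$ is injective, they give two solutions of (1.2), contradicting uniqueness. ∎

In each similarity class of critical tuples we fix a normalized representative and one such curve. We define the *weight*
$$w(C)=\frac{k-1}{k+1}\in\Big\{\frac13,\frac12,1\Big\}.$$

**Proposition 4.2 (Estimates near a critical tuple).** *Let $C$ be normalized critical, with order $k$ and weight $w$.*

1. *As $\varepsilon\downarrow0$,*
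$$\|L_{(1-\varepsilon)C}^{-1}\|\lesssim\frac1{\varepsilon\vartheta},\qquad\vartheta:=\varepsilon^{1/(k-1)}.$$
2. *There is a real analytic family of tuples $C(\zeta)$ such that $C$ is an orthogonal direct summand of $C(0)$ and, for small $\zeta>0$ and $\varepsilon=\zeta^{12w}$,*
$$C(\zeta)=C(0)+O(\varepsilon^{1/2}),\qquad C(\zeta)C(\zeta)^*\le1-c\varepsilon, \tag{4.2}$$
$$L_{C(\zeta)}=g_1(\zeta)\big(L_{C(0)}+\zeta^{6+6w}Y(\zeta)\big)g_2(\zeta). \tag{4.3}$$
*Here $c>0$, the matrices $g_1,g_2$ are analytic and invertible at $0$, and $Y$ is an analytic family of pencils.*
3. *The pencil $L_{C(0)}$ is injective, and $\mu_u(L_{C(0)}^{-1})\lesssim u^{-(1+w)/2}$.*

*Proof.* Let $T(\Theta)=(-m(\Theta)A_i)_i$ and $\check P=\operatorname{Im}m/\operatorname{Im}\Theta$. By (3.5),
$$\Phi_{T(\Theta)}[\check P]=\check P-\frac{\operatorname{Im}z}{\operatorname{Im}\Theta}\,mm^*. \tag{4.4}$$

(1) Put $\lambda=1-\varepsilon$ and $r=c\vartheta$ with $c$ small. For $|\Theta|\le r$, (4.1) and (4.4) give $(\operatorname{rad}T(\Theta))^2\le1+\varepsilon$. Hence $H(\Theta)=L_{\lambda T(\Theta)}^{-1}$ is holomorphic on this disc. Moreover,
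$$L_{\lambda T}=\lambda m\Big(\lambda^{-1}m^{-1}+\sum_iA_i\otimes s_i+\lambda S[m]\Big),$$
and the imaginary part of the bracket is $-(\lambda^{-1}-\lambda)Q-\lambda\operatorname{Im}z$. By (4.1) it is definite, of size $\gtrsim\varepsilon|\operatorname{Im}\Theta|$. So $\|H(\Theta)\|\lesssim(\varepsilon|\operatorname{Im}\Theta|)^{-1}$. On the circle $|\Theta|=r$ we have $|\Theta^2-r^2|=2r|\operatorname{Im}\Theta|$. The maximum principle for $(\Theta^2-r^2)H(\Theta)$ yields $\|H(0)\|\lesssim(\varepsilon r)^{-1}$.

(2) For $k=\infty$ take $C(\zeta)=(1-\zeta^{12})C$. For $k\in\{2,3\}$ put $\Theta=e^{\mathrm i\psi}\zeta^{12/(k+1)}$, where $\psi\in(0,\pi)$ makes the leading term of $z(\Theta)$ positive imaginary. Then
$$|\Theta|\le\varepsilon^{1/2},\qquad|z|\sim\zeta^{6+6w},\qquad\operatorname{Im}z/\operatorname{Im}\Theta\sim\varepsilon .$$
Take $C(\zeta)=\check P^{-1/2}T(\Theta)\check P^{1/2}$. The matrix $P_0$ is block diagonal and scalar on the block of $C$, so $C$ is a summand of $C(0)$. Now (4.4) gives (4.2), and (3.4) gives (4.3).

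(3) Put $W=L_{C(0)}+\zeta^{6+6w}Y(\zeta)$. By (3.3), (4.2) and (4.3), $\|W^{-1}\|_2^2\lesssim\zeta^{-12w}$. Let $e$ be the spectral projection of $|L_{C(0)}|$ for $[0,\zeta^{6+6w}]$. Then $\|e\|_2^2\le\|W^{-1}\|_2^2\|We\|^2\lesssim\zeta^{12}$, which is the claim. ∎

By triangularization, (3) shows that $L_T$ is injective whenever $\operatorname{rad}T\le1$.

## 5. Rate of approach to the critical tuples

Return to arbitrary data and their pencil $L$. Fix an orthogonal projection $J\in\mathbb C^{n\times n}$ and an integer $K\ge1$. For small $\eta>0$ put
$$Z=\eta J+\eta^K(1-J),\qquad G=(L-\mathrm iZ)^{-1},\qquad m=\mathbb EG,$$
and define $T,P,Q$ as in Section 3. Uniqueness for (2.1) makes $m$ semialgebraic, so all these complex matrices are Puiseux. We have $P=\mathbb E[GZG^*]=\mathbb E[G^*ZG]$ and $\|Z^{1/2}GZ^{1/2}\|\le1$. The control parameter is
$$t=\operatorname{Tr}ZP=\|Z^{1/2}GZ^{1/2}\|_2^2 . \tag{5.1}$$

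Let $P=gg^*$ be the Cholesky factorization, and put $\widetilde T=g^{-1}Tg$ and $\widetilde B=g^{-1}mZ^{1/2}$. By (3.4) and (3.5),
$$\widetilde T\widetilde T^*+\widetilde B\widetilde B^*=1,\qquad L_{\widetilde T}=\widetilde BZ^{-1/2}(L-\mathrm iZ)g. \tag{5.2}$$
In particular $\widetilde T(0)=\lim_{\eta\downarrow0}\widetilde T$ exists and has radius at most one.

Let $C$ be a normalized critical composition factor of $\widetilde T(0)$, and let $M=M_{T,C}$. By Lemma 3.1, $M$ is a contraction for both Hilbert norms
$$\|X\|_P:=\|g^{-1}X\|_\sigma\qquad\text{and}\qquad\|X\|_Q .$$
Let $\Pi^0$ be the spectral projection of $M$ for the eigenvalues that tend to $1$.

**Proposition 5.1 (Rate of approach).** *We have $\|(1-M)\Pi^0\|_P\lesssim t^{w(C)}$.*

*Proof.* Write $D=\eta\,\partial_\eta$.

*Step 1 (The eigenvalues near one).* Since $\widetilde B$ is invertible, (3.6) shows that $1$ is not an eigenvalue of $M$ for $\eta>0$. An eigenvalue tending to $1$ is therefore a Puiseux series $1-c\eta^\beta+\dots$ with $c\ne0$ and $\beta>0$. For complex $\eta$ with $|\arg\eta|<\pi/(2K)$ we still have $\operatorname{Im}(\mathrm iZ)>0$. The series thus has modulus at most one throughout this sector, which forces
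$$\operatorname{Re}c>0. \tag{5.3}$$
From now on let $\beta$ be the smallest exponent that occurs, and let $\varepsilon=\eta^\beta$. Let $\Pi$ be the spectral projection for the eigenvalues with this exponent. We claim that, in both norms,
$$\|\Pi\|\lesssim1,\qquad\|(1-M)\Pi^0\|\lesssim\varepsilon. \tag{5.4}$$

In a Puiseux orthonormal basis for either norm, $M$ is bounded and hence converges. So $\Pi^0$ converges. On its range, $1-M$ has non-negative real part with trace $O(\varepsilon)$, so the real part is $O(\varepsilon)$. In Schur form the off-diagonal entries are controlled by the real part, and the diagonal entries are $O(\varepsilon)$. Thus $(1-M)\Pi^0/\varepsilon$ is bounded and converges. Finally, $\Pi$ is its spectral projection for the eigenvalues with non-zero limit, so $\Pi$ converges as well. This proves (5.4).

With $\vartheta=\varepsilon^{1/(k-1)}$ we have $\varepsilon^{1/w(C)}=\varepsilon\vartheta^2$. It remains to show
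$$\varepsilon\vartheta^2\lesssim t. \tag{5.5}$$

*Step 2 (A first bound on the derivative).* We have $DG=\mathrm iG(DZ)G$ and $0\le DZ\le KZ$. The Cauchy–Schwarz inequality and (3.5) give
$$\|P^{-1/2}(DG)P^{-1/2}\|_1\lesssim1,\qquad\pm DP\le KP,\qquad\pm DQ\le KQ. \tag{5.6}$$
For $0<\lambda<1$ and a matrix $W$ over $\mathcal M$, consider the linear map
$$W[\lambda]:\ X\mapsto\sum_{\mathbf i}\lambda^{|\mathbf i|}\,\widehat W(\mathbf i)\,X\,(C^{\mathbf i})^* .$$
By (3.2), its matrix elements have the form $\varphi(xy^*)$, where $x$ is an entry of $W$ and $y$ is an entry of $L_{\lambda C}^{-1}$. Hence $\|W[\lambda]\|\lesssim\|W\|_1\|L_{\lambda C}^{-1}\|$.

Since $G=L_T^{-1}m$, we have $G[\lambda]=(1-\lambda M)^{-1}m$. Put $\Xi=(Dm)m^{-1}$, so that $DM=\Xi M$. Differentiating at fixed $\lambda$ gives
$$(DG)[\lambda]=(1-\lambda M)^{-1}\,\Xi\,(1-\lambda M)^{-1}m .$$
Now set $\lambda=1-\varepsilon$. Proposition 4.2(1), (5.6) and $m^*Qm=P$ imply
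$$\|(1-\lambda M)^{-1}\Xi(1-\lambda M)^{-1}X\|_P\lesssim(\varepsilon\vartheta)^{-1}\|X\|_Q .$$
Replace $X$ by $(1-\lambda M)MX$ with $X\in\operatorname{ran}\Pi$, and apply $\Pi(1-\lambda M)$ to the vector on the left. By (5.4) each operation gains a factor $\varepsilon$. Therefore
$$\|\Pi(DM)X\|_P\lesssim\frac\varepsilon\vartheta\,\|X\|_Q,\qquad X\in\operatorname{ran}\Pi. \tag{5.7}$$

*Step 3 (Comparison of the two norms).* We show that
$$\|X\|_Q\gtrsim\vartheta\|X\|_P,\qquad X\in\operatorname{ran}\Pi. \tag{5.8}$$
The matrix $g^{-1}Dg$ is triangular with real diagonal, and its real part is bounded by (5.6). So it is bounded. Since $D$ does not lower the order of a Puiseux series, each Puiseux family $X$ satisfies $\|DX\|_P\lesssim\|X\|_P$. A Cholesky factor of $Q$ gives $\|DX\|_Q\lesssim\|X\|_Q$ in the same way.

Let $\mathcal K$ be the space of Puiseux families $X\in\operatorname{ran}\Pi$ with $\|X\|_P=O(1)$, modulo those with $\|X\|_P=o(1)$. It has complex dimension $\operatorname{rank}\Pi$. Let $\mathcal S\subset\mathcal K$ consist of the classes that have a representative with $\|X\|_Q=o(\vartheta)$.

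By (5.4), the operators $\Gamma=(1-M)/\varepsilon$ and $\nabla=\Pi D$ act on $\mathcal K$ and preserve $\mathcal S$. They satisfy
$$[\nabla,\Gamma]X=-\varepsilon^{-1}\Pi(DM)X-\beta\,\Gamma X .$$
On $\mathcal S$ the first term vanishes by (5.7). So $\Gamma|_{\mathcal S}$ is a multiple of a commutator and has trace zero. Its eigenvalues have positive real part by (5.3), hence $\mathcal S=0$. The minimum of $\|X\|_Q/\|X\|_P$ on $\operatorname{ran}\Pi$ is attained by a Puiseux family, so (5.8) follows.

*Step 4 (A second bound on the derivative).* Fix $\eta$ and change basis by $g(\eta)$, keeping this matrix frozen when we differentiate. In this step $T$ and $B$ denote $g^{-1}Tg$ and $g^{-1}mZ^{1/2}$, and $Q$ denotes $g^*Qg$. The operator
$$F=L_T^{-1}B=g^{-1}GZ^{1/2}$$
satisfies $\mathbb E[FF^*]=1$. Its coefficients form the Poisson kernel of $T$ in the sense of Popescu [19]. Its derivative is
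$$DF=F\big(\mathrm iZ^{-1/2}(DZ)GZ^{1/2}+Z^{-1/2}D(Z^{1/2})\big),$$
and the bracket is bounded in operator norm. Put $Y=\mathbb E[(DF)F^*]$ and $F'=DF-YF$. Then $\mathbb E[F'F^*]=0$ and $P':=\mathbb E[F'F'^*]\lesssim1$.

With $T_i'=DT_i+[T_i,Y]$ and $B'=DB-YB$, formula (3.2) gives
$$\widehat{F'}(\emptyset)=B',\qquad\widehat{F'}(i\mathbf i)=T_i'\widehat F(\mathbf i)+T_i\widehat{F'}(\mathbf i).$$
Summing over words in $\mathbb E[F'F^*]$ and $\mathbb E[F'F'^*]$, we obtain
$$T'T^*+B'B^*=0,\qquad T'T'^*+B'B'^*=P'-\Phi_T[P'].$$
Pair the second identity with $Q$ and use (3.5):
$$\operatorname{Tr}Q(T'T'^*+B'B'^*)=\operatorname{Tr}(P'g^*Zg)\lesssim t. \tag{5.9}$$
By the first identity, $M':=M_{T',C}=DM+[M,Y]$ can be written as
$$M'X=\sum_iT_i'(XC_i^*-T_i^*X)-B'B^*X .$$
For $X\in\operatorname{ran}\Pi$, the bounds (3.6), (5.4), (5.9) and then (5.8) give
$$\|\Pi M'X\|_Q\lesssim(t\varepsilon)^{1/2}\|X\|_P\lesssim(t\varepsilon)^{1/2}\vartheta^{-1}\|X\|_Q .$$
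On the other hand, $\Pi$ commutes with $M$, so $\operatorname{Tr}\Pi M'=\operatorname{Tr}\Pi\,DM=D\operatorname{Tr}\Pi M$. By (5.3) the last quantity has modulus $\sim\varepsilon$. Hence $\varepsilon\lesssim(t\varepsilon)^{1/2}/\vartheta$, which is (5.5). ∎

## 6. Quantization of the exponent

In this section we prove Theorem 2.5.

### 6.1. Reduction to a corner of the resolvent

Let $R=UY^{-1}V\neq0$. Put $L=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}$ and $W=\operatorname{diag}(V,U^*)$. Then $W^*L^{-1}W=\begin{pmatrix}0&R^*\\R&0\end{pmatrix}$. If $J$ projects onto $\operatorname{ran}W$, this operator and $JL^{-1}J$ have comparable singular values. We may therefore assume that
$$R=JL^{-1}J\ne0$$
with $L$ Hermitian and injective.

By (5.1), $t\sim N_{Z^{1/2}L^{-1}Z^{1/2}}(1)$. For $K=1$ this shows that $N_{L^{-1}}(\eta)$ is comparable to a Puiseux function. It tends to zero, so it is $O(\eta^{\alpha_0})$ for some $\alpha_0>0$. For general $K$, the difference $X=Z^{1/2}L^{-1}Z^{1/2}-\eta R$ then satisfies $N_X(1)\lesssim\eta^{K\alpha_0/2}$. Fix $K$ so large that this is $o(\eta^2)$. Since $N_R(\eta)\gtrsim\eta^2$, we obtain
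$$N_R(\eta)\sim t\sim\eta^\alpha,\qquad\alpha=\frac2{1+w}, \tag{6.1}$$
for some $w\ge0$. We must prove that $6w$ is an integer and that $R$ is bounded if $w<\frac13$. The theorem then holds with $\kappa=6+6w$.

### 6.2. Normal form

**Lemma 6.1 (Normal form).** *After a Puiseux change of basis that is bounded and has a bounded inverse, the pair $(\widetilde T,\widetilde B)$ takes the form $(T^0+N,B)$ with the following properties.*

1. *$T^0=\bigoplus_{j\ge0}C^{(j)}$ is constant. The blocks with $j\ge1$ are normalized critical, and $C^{(0)}C^{(0)*}<1$. The block $j=0$ may be absent.*
2. *$N(0)$ vanishes outside the blocks $(0,l)$ with $l\ge1$.*
3. *With $w_0=0$ and $w_j=w(C^{(j)})$ for $j\geq1$,*
$$N_{jl}=O(t^{w_j/2}),\qquad B_j=O(t^{w_j/2}),\qquad N_{jl}C^{(l)*}=O(t^{(w_j+w_l)/2}). \tag{6.2}$$

*Proof.* For each class $C$ of critical composition factors of $\widetilde T(0)$, take a Puiseux $\sigma$-orthonormal basis of the spectral subspace of $M=M_{\widetilde T,C}$ for the eigenvalues tending to $1$. List all these matrices as $X_1,X_2,\dots$. Let $C^{(j)}$ be the tuple belonging to $X_j$, and put $\varepsilon_j=t^{w_j}$. By Proposition 5.1,
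$$\sum_i\widetilde T_iX_lC_i^{(l)*}=X_l-\sum_{j\ge1}\gamma_{jl}X_j,\qquad\gamma_{jl}=O(\varepsilon_l), \tag{6.3}$$
where the scalar $\gamma_{jl}$ vanishes unless $C^{(j)}=C^{(l)}$. Now (3.6) gives
$$X_j^*\widetilde T_i=C_i^{(j)}X_j^*+O(\varepsilon_j^{1/2}),\qquad X_j^*\widetilde B=O(\varepsilon_j^{1/2}). \tag{6.4}$$
Multiplying (6.3) by $X_j^*$, we find
$$(1-M_{C^{(j)},C^{(l)}})(X_j^*X_l)=\sum_{l'}\gamma_{l'l}X_j^*X_{l'}+O(\varepsilon_j^{1/2}).$$
If the two classes differ, the operator on the left is invertible, and the sum can be absorbed because $\gamma_{l'l}\to0$. If they agree, the right side is $O(\varepsilon_j^{1/2})$. Then $X_j^*X_l$ is scalar up to this error, and orthonormality determines the scalar. In both cases
$$X_j^*X_l=\delta_{jl}+O(\varepsilon_j^{1/2}).$$

Let $X_0$ be a Puiseux isometry onto the orthogonal complement of the ranges of the $X_j$, and put $X=(X_0,X_1,\dots)$. Then $X(0)$ is unitary. Since $X^{-1}=X^*-(X^*X-1)X^{-1}$, the $j$-th block row of $X^{-1}$ is $X_j^*+O(\varepsilon_j^{1/2})$.

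Define $C^{(0)}=(X^{-1}\widetilde TX)_{00}(0)$, $N=X^{-1}\widetilde TX-T^0$ and $B=X^{-1}\widetilde B$. Property (2) and the first two bounds in (6.2) follow from (6.4). For $l\ge1$, (6.3) says that $N_{jl}C^{(l)*}=-\gamma_{jl}$, with $\gamma_{0l}=0$. This gives the third bound. For $l=0$ it follows from the first.

By Lemma 3.1(3), the blocks with $j\ge1$ exhaust the critical composition factors of $\widetilde T(0)$. Hence $\operatorname{rad}C^{(0)}<1$. A constant similarity in this block achieves $C^{(0)}C^{(0)*}<1$ and preserves the other properties. ∎

### 6.3. A triangular realization

Write $T=T^0+N$. By (5.2),
$$JGJ=UL_T^{-1}BJ,\qquad U=\eta^{-1/2}JgX,\qquad\|U\|^2\lesssim t/\eta^2\sim t^{-w}, \tag{6.5}$$
where $X$ is the change of basis in Lemma 6.1. Expand all complex matrices in a common variable $\xi=\eta^{1/\nu}$, and denote the coefficient of $\xi^p$ by the subscript $[p]$. Choose $q\ge0$ with $U=O(\xi^{-q})$.

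The second identity in (5.2) is an identity between the coefficient matrices of two pencils. It therefore holds for formal Laurent series in $\xi$ over $\mathcal U$. Both $L$ and $L_{T(0)}$ are invertible over $\mathcal U$, so we may invert it formally. Comparing constant terms in (6.5) gives
$$R=\sum_{0\le p'\le p\le q}U_{[-p]}\,(L_T^{-1})_{[p-p']}\,B_{[p']}J=\mathbf UL_{\mathbf T}^{-1}\mathbf B. \tag{6.6}$$
Here $\mathbf T$ is the constant tuple of multiplication by $T(\xi)$ on $\mathbb C^n[\xi]/(\xi^{q+1})$, while $\mathbf U=(U_{[-p]})_p$ and $\mathbf B=(B_{[p]}J)_p$.

Index the blocks of $\mathbf T$ by *nodes* $x=(p,j)$. Put $C_x=C^{(j)}$, $w_x=w_j$ and $h(x)=p/(\nu\alpha)$, so that $\xi^p\sim t^{h(x)}$. Then $\mathbf T=\bigoplus C_x+\mathbf N$. Draw an edge $y\to x$ when $\mathbf N_{xy}\ne0$. By Lemma 6.1(2) this graph has no cycles. The bounds (6.2) and (6.5) become
$$\begin{aligned}
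\mathbf N_{xy}\ne0&\implies h(x)-h(y)\ge w_x/2,\\
\mathbf N_{xy}C_y^*\ne0&\implies h(x)-h(y)\ge(w_x+w_y)/2,\\
\mathbf B_x\ne0&\implies h(x)\ge w_x/2,\\
\mathbf U_x\ne0&\implies h(x)\le w/2.
\end{aligned} \tag{6.7}$$

The pencil $L_{\mathbf T}$ is block triangular. So (6.6) is a finite sum of products of bounded operators and inverses $L_{C_x}^{-1}$. Only nodes on a directed path from the support of $\mathbf B$ to that of $\mathbf U$ appear, and (6.7) gives $w_x\le w$ for them. If $w<\frac13$, none of these nodes is critical, and **$R$ is bounded**.

Now put
$$h'=\lfloor12h\rfloor/12,\qquad w'=\lfloor6w\rfloor/6 .$$
Every $w_x/2$ lies in $\frac1{12}\mathbb Z$, so (6.7) remains true with $(h',w')$ in place of $(h,w)$. The next lemma and (6.1) give $w\le w'$. Thus **$6w$ is an integer**, which completes the proof of Theorem 2.5.

**Lemma 6.2 (Upper bound from the rounded exponents).** *For every $\delta\in(0,1)$ we have $N_R(\eta)\lesssim\eta^{2(1-\delta)/(1+w')}$.*

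*Proof. Step 1 (Regularization).* At each critical node, replace $C_x$ by the family $C_x(\zeta)$ from Proposition 4.2(2). Pad $\mathbf N,\mathbf B,\mathbf U$ with zeros if the block becomes larger. At the other nodes put $C_x(\zeta)=C_x$. Define
$$\mathbf T(\zeta)=\bigoplus_xC_x(\zeta)+\mathbf N,\qquad R(\zeta)=\mathbf UL_{\mathbf T(\zeta)}^{-1}\mathbf B,$$
so that $R(0)=R$. We claim that
$$\|R(\zeta)\|_2^2\lesssim\zeta^{-12w'}. \tag{6.8}$$

Choose integers $n_x\ge1$ that increase strictly along edges, and a small constant $\theta>0$. Put
$$\Lambda=\operatorname{diag}(\theta^{n_x}\zeta^{12h'(x)}),\qquad E=\operatorname{diag}(\zeta^{12w_x}),$$
and let $\mathbf N'=\Lambda\mathbf N\Lambda^{-1}$, $\mathbf B'=\Lambda\mathbf B$ and $\mathbf T'=\Lambda\mathbf T(\zeta)\Lambda^{-1}$. By (4.2) and the rounded form of (6.7), the three matrices
$$E^{-1/2}\mathbf N',\qquad E^{-1/2}\mathbf B',\qquad E^{-1/2}\mathbf N'\Big(\bigoplus_xC_x(\zeta)\Big)^*E^{-1/2}$$
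are $O(\theta)$, uniformly in $\zeta$. For small $\theta$ it follows that
$$\mathbf T'\mathbf T'^*+\mathbf B'\mathbf B'^*\le1-cE+O(\theta)E\le1 .$$
Also $\operatorname{rad}\mathbf T'<1$ by triangularity. Now (3.3) and $\|\mathbf U\Lambda^{-1}\|\lesssim\zeta^{-6w'}$ prove (6.8).

*Step 2 (Expansion off a small subspace).* For a family $X(\zeta)$ of matrices over $\mathcal U$, let $\operatorname{ord}X$ be the supremum of all $\gamma$ such that
$$\mu_{c\zeta^{12(1-\delta)}}(X(\zeta))=O(\zeta^\gamma)\quad\text{for every fixed }c>0 .$$
By (2.3), $\operatorname{ord}(X+Y)\ge\min\{\operatorname{ord}X,\operatorname{ord}Y\}$ and $\operatorname{ord}XY\ge\operatorname{ord}X+\operatorname{ord}Y$.

Call $X$ *expandable* if there are constant $X_p$ such that the orders of $X-\sum_{p<q}X_p\zeta^p$, $q\ge0$, are larger than $-\infty$ and tend to $+\infty$. Analytic families of bounded operators are expandable. So are sums and products of expandable families.

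Consider a critical node and put $e=6+6w_x$. By Proposition 4.2(3), $W=L_{C_x(0)}^{-1}$ has order at least $-(1-\delta)e$. By (3.1), (4.2) and (4.3), the operator norm of $(L_{C_x(0)}+\zeta^eY)^{-1}$ is bounded by a power of $1/\zeta$. Iterating the resolvent identity, we see that the remainders of the series
$$(L_{C_x(0)}+\zeta^eY)^{-1}=\sum_{p\ge0}(-\zeta^eWY)^pW$$
have orders tending to infinity. After inserting the Taylor series of $Y$, a term of degree $p$ in $\zeta$ has order at least $\delta p-e$. Hence $L_{C_x(\zeta)}^{-1}$ is expandable. By triangularity $R(\zeta)$ is expandable, with constant term $R$.

*Step 3 (Richardson extrapolation).* Choose $c_1,\dots,c_q$ with $\sum_lc_ll^p=\delta_{p0}$ for $0\le p<q$, and put $R'=\sum_lc_lR(l\zeta)$. For large $q$, Step 2 gives $\operatorname{ord}(R-R')>0$. Together with (6.8) this yields
$$N_R(\eta)\lesssim N_{R'}(\eta)+N_{R-R'}(\eta)\lesssim\eta^2\zeta^{-12w'}+\zeta^{12(1-\delta)}+\eta^2 .$$
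Take $\zeta^{12}=\eta^{2/(1+w')}$. ∎

**Remark 6.3.** If all critical composition factors of $\widetilde T(0)$ have weight one, we may round $h$ down to $\frac12\mathbb Z$. The same argument then shows that $w$ is an integer.

## 7. Proofs of the main results

*Proof of Theorem 2.1.* The function $z\mapsto m(z)$ is semialgebraic, and so is
$$\rho(\tau)=\lim_{\eta\downarrow0}\frac1{\pi n}\operatorname{Im}\operatorname{Tr}m(\tau+\mathrm i\eta)\in[0,\infty].$$
The singular part of the measure is carried by the set where this limit is infinite. That set is semialgebraic and null, hence finite. On each side of $\tau_0$ the density is a Puiseux function. Let $\gamma>-1$ be the smaller of the two leading exponents. We absorb $\tau_0$ into $a$, so that $\tau_0=0$.

Let $L^+$ be the inverse of $L$ on $(\ker L)^\perp$, extended by zero. We check that it is rational. Take $Z=\eta$ in Section 5. As a formal Laurent series over $\mathcal U$, the inverse of $L-\mathrm i\eta$ is
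$$\mathrm i\eta^{-1}1_{\{0\}}(L)+\sum_{p\ge0}(\mathrm i\eta)^p(L^+)^{p+1}.$$
By (5.2) it also equals $\eta^{-1/2}gL_{\widetilde T}^{-1}\widetilde B$, since $L_{\widetilde T(0)}$ is injective. Comparing constant terms as in (6.6) shows that $L^+$ is rational.

The operator $L^+$ is unbounded, so Theorem 2.5 gives
$$n\int_{\tau\ne0}\min\{1,\eta^2/\tau^2\}\,\rho(d\tau)=N_{L^+}(\eta)\sim\eta^{12/\kappa},\qquad\kappa\ge8 .$$
The integral is comparable to $\eta^{1+\gamma}$ if $\gamma<1$, and is $O(\eta^2|\log\eta|)$ otherwise. Hence $\gamma=12/\kappa-1$. Section 8.1 shows that every $\kappa\ge8$ occurs. ∎

*Proof of Theorem 2.2.* Let $\tau_0=0$ and $Z=\eta$. The pencil $L$ is injective, $L^{-1}$ is unbounded, and $t\sim\eta^{12/\kappa}$.

*Part (2).* With $f=m^{-1}g$ we have $(L-\mathrm i\eta)g=fL_{\widetilde T}$. Let $(g_0,f_0)\ne0$ be the leading Puiseux coefficient of the pair $(g,f)$. Then
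$$Lg_0=f_0L_{\widetilde T(0)} .$$
Both pencils are invertible over $\mathcal U$, so $\operatorname{rank}g_0=\operatorname{rank}f_0$. Also $a$ and all $A_i$ map $\operatorname{ran}g_0$ into $\operatorname{ran}f_0$. Indecomposability forces $g_0$ and $f_0$ to be invertible. Thus $m(\mathrm i\eta)$ converges to the invertible matrix $m_0=g_0f_0^{-1}$.

If $\operatorname{Im}m_0\ne0$, then $t\sim\eta$ and $\kappa=12$. In this case $0$ is not an edge, because a jump of the density would make $\operatorname{Re}\operatorname{Tr}m(\mathrm i\eta)$ diverge.

If $m_0$ is Hermitian, put $C_i=-m_0A_i$, so that $L=m_0^{-1}L_C$. Indecomposability makes $C$ irreducible. We have $\operatorname{rad}C\le1$ by continuity, with equality because $L^{-1}$ is unbounded. We are thus in the first case of the proof of Lemma 4.1, with the given data. The curve constructed there contains $(m(\mathrm i\eta),\mathrm i\eta)$, so $k\in\{2,3\}$. By (4.1), $t\sim\eta^{1+1/k}$, which gives $\kappa=8$ or $\kappa=9$.

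If $k=3$, the equation $z(\Theta)=\tau$ has a root in the upper half-plane for small real $\tau\neq0$ of either sign. By uniqueness for (1.2), the nearby root for $\tau+\mathrm i\eta$ gives $m(\tau+\mathrm i\eta)$. The density is then positive on both sides. So for indecomposable data an edge always has $\kappa=8$.

*Part (1).* Replacing $L$ by $-L$ if necessary, assume that $L^{-1}$ is bounded below. Both this property and $\kappa$ are invariant under congruence by boundedly invertible operators. We use induction on $n$. The indecomposable case was just settled, so let $\mathcal V,\mathcal W$ be decomposing subspaces.

If $\mathcal V\cap\mathcal W=0$, then $L$ is congruent to a direct sum of two smaller Hermitian pencils, and the claim follows by induction. Otherwise the coefficients of $L$ map $\mathcal V\cap\mathcal W$ into $(\mathcal V+\mathcal W)^\perp$, which has the same dimension. In an adapted basis,
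$$L=\begin{pmatrix}0&0&L_1^*\\0&L_2&*\\L_1&*&*\end{pmatrix},\qquad
L^{-1}=\begin{pmatrix}H&*&Y\\ *&L_2^{-1}&0\\Y^*&0&0\end{pmatrix},\qquad Y=L_1^{-1}.$$
If $Y$ is bounded, elimination of the starred blocks makes $L$ congruent to $L_2\oplus\begin{pmatrix}0&L_1^*\\L_1&0\end{pmatrix}$, and induction applies to $L_2$.

If $Y$ is unbounded, Theorem 2.5 gives $N_Y(\eta)\sim\eta^\alpha$ with $\alpha\le3/2$. Choose $c>0$ with $L^{-1}+c\ge0$. A Schur complement gives $H+c\ge YY^*/c$. For $0<\theta<1$, splitting the integral according to whether $\eta\mu_u(Y)$ exceeds $\theta$ shows
$$N_Y(\eta)\le\theta^{-2}N_{YY^*}(\eta^2)+\theta^2N_Y(\eta/\theta).$$
For small fixed $\theta$ the last term can be absorbed. Hence $N_{L^{-1}}(\eta^2)\gtrsim\eta^\alpha$. This means $24/\kappa\le3/2$, that is, $\kappa\ge16$.

*Part (3).* For $a=0$, uniqueness gives $m(\mathrm i\eta)=\mathrm iP$ and $P(\eta+S[P])=1$. Thus $t\gtrsim\eta$ for every Hermitian pencil without constant term.

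Moreover, $\widetilde T_i=-\mathrm ig^*A_ig$ is anti-Hermitian and $\|\widetilde B\|_2^2=t\to0$. By (5.2), $\sum\widetilde T_i(0)^2=-1$, and each critical composition factor $C$ inherits this identity. So $L_C$ has no constant term. The bound $t\gtrsim\eta$ for its Hermitization gives $N_{L_C^{-1}}(\eta)\gtrsim\eta$. Proposition 4.2(3) now forces $w(C)=1$, and Remark 6.3 applies. ∎

*Proof of Corollary 2.3.* By self-adjoint linearization [4], the polynomial $p$ is the Schur complement $L_{11}-L_{12}L_{22}^{-1}L_{21}$ of a Hermitian pencil $L$ in which $L_{22}$ has a bounded inverse. Let $J$ project onto the first block. Then $\mathbb E(p-z)^{-1}$ is the corresponding corner of $\lim_{\delta\downarrow0}m(zJ+\mathrm i\delta)$, so it is semialgebraic. As before, the distribution of $p$ consists of finitely many atoms and a semialgebraic density.

The pencil $L-\tau_0J$ is congruent to $(p-\tau_0)\oplus L_{22}$ by a boundedly invertible operator. The two operators therefore have kernels of equal dimension and comparable singular values. When they are injective, one inverse is semibounded exactly when the other is. Apply Theorems 2.1 and 2.2(1) to $L-\tau_0J$ at the origin. ∎

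## 8. Examples

### 8.1. Every exponent occurs

For an injective $y\in\mathcal M$, put $t=\varphi\big(\eta^2(\eta^2+y^*y)^{-1}\big)$. By definition, the $S$-transform of $y^*y$ satisfies
$$S_{y^*y}(t-1)=\frac{t}{\eta^2(1-t)} .$$
So $t\sim\eta^{2/(1+w)}$ is equivalent to $S_{y^*y}(t-1)\sim t^{-w}$. The $S$-transform is multiplicative on $(-1,0)$ under free multiplicative convolution [5]. Consequently $w$ is additive for products of $*$-free factors.

For $y=2-s_1$, the semicircle law gives $t\sim\eta^{3/2}$, so $w=\frac13$. Next let $y=1-c$ with $c=(s_1+\mathrm is_2)/\sqrt2$ circular. Equation (1.2) for its Hermitization gives $t=\eta v$, where
$$v=\frac{\eta+v}{1+(\eta+v)^2}.$$
Hence $v\sim\eta^{1/3}$ and $w=\frac12$.

Take $p$ factors of the first kind and $q$ of the second, in disjoint sets of variables. Let $Y$ be the upper bidiagonal pencil with these factors on the diagonal and ones above it. Row and column operations with polynomial entries transform $Y$ into the direct sum of their product and an identity. The Hermitian pencil $\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}$ therefore has
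$$\kappa=6+2p+3q$$
at the origin. Every integer $\kappa\ge8$ has this form.

For instance, $Y=\begin{pmatrix}2-s_1&1\\0&2-s_2\end{pmatrix}$ gives a $4\times4$ Dyson equation with $\rho(\tau)\sim|\tau|^{1/5}$. The bound $\kappa\ge16$ for non-regular edges is also attained, since the density of $(2-s_1)^2$ is comparable to $\tau^{-1/4}$ at its left edge.

### 8.2. A new exponent for the vector equation

Consider (1.1) in the form
$$-\frac1{m_1}=z+m_4,\qquad-\frac1{m_2}=z-2+m_2+m_4,$$
$$-\frac1{m_3}=z+1+m_4,\qquad-\frac1{m_4}=z+m_1+m_2+m_3 .$$
The matrix $(s_{xy})$ is symmetric and primitive, so boundedness of $m$ is the only hypothesis of [1, Theorem 2.6] that fails.

For small $\zeta=z+m_4$ in the upper half-plane, the first three equations give $m_1=-1/\zeta$ and $m_2+m_3=-(-\zeta)^{1/2}+O(\zeta)$. The fourth becomes $z=-\zeta(\zeta-z)(z+m_2+m_3)$, which has a solution $z=(-\zeta)^{5/2}(1+o(1))$. For $z=\mathrm i\eta$ there is thus a root
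$$\zeta=e^{2\pi\mathrm i/5}\eta^{2/5}(1+o(1)).$$
All four components then lie in the upper half-plane, so this is the solution of (1.1). We find $\operatorname{Im}m_1(\mathrm i\eta)\sim\eta^{-2/5}$ and $\kappa=20$. The exponent $-2/5$ is not of the form $-\ell/(\ell+2)$ found for $a=0$.
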